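# The singularity theorems of Penrose and Hawking below Lipschitz regularity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Penrose's singularity theorem, and the globally hyperbolic form of Hawking's, for $n$-dimensional metrics of class $W^{1,7n}_{\rm loc}$. The energy conditions are imposed in the sense of distributions, and nothing else is assumed about the curvature. Penrose's theorem in this form is new even for Lipschitz metrics. The main step is an a priori estimate: the null energy condition bounds the blueshift along achronal light rays, although the Christoffel symbols may be unbounded. As a consequence, the null energy condition excludes causal bubbles in this class.

## 1. Introduction

### 1.1 The problem and previous results

Kunzinger, Steinbauer and Vickers [11] study manifold-valued generalized functions as part of a programme to do general relativity with distributional curvature. A generalized geodesic is represented by a net of geodesics of regularised metrics $g_\varepsilon$. The net stays locally in a compact set, but its velocities may blow up as $\varepsilon\to0$. A central test for this programme is the question of Hawking and Ellis [9, §8.4]: can the singularities predicted by Penrose and Hawking be avoided by a mere loss of differentiability?

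The best previous results known to us are these.

* **Penrose's theorem** holds for $C^{1,1}$ metrics (Kunzinger–Steinbauer–Vickers [12]) and for $C^1$ metrics (Graf [8]). The Lipschitz case is left open in [3, §1].
* **Hawking's theorem** holds for Lipschitz metrics (Calisti–Graf–Hafemann–Kunzinger–Steinbauer [3]; see also [1]). It holds for $W^{1,p}$ metrics, $p>2n$, if the full Riemann tensor lies in $L^p$ (Kunzinger–Reintjes–Steinbauer–Vega-González [10]). That assumption makes the metric $C^1$ in other coordinates, and it excludes thin shells and impulsive waves.
* **Synthetic versions** [4, 5] hold on rougher spaces. They assume optimal-transport inequalities in place of distributional energy conditions. In the null case the affine parameter is part of the data; see [2].

Lipschitz regularity has been regarded as a threshold, because causality theory breaks down below it. The Chruściel–Grant metrics [6]
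$$-(du+(1-|u|^\lambda)dx)^2+dx^2+|dy|^2,\qquad 0<\lambda<1,$$
have *causal bubbles*: open sets that can be reached from a point by causal curves but not by piecewise $C^1$ timelike ones. For any finite $p$ they lie in $W^{1,p}_{\rm loc}$ when $\lambda$ is close to $1$. We show that the energy condition removes this obstruction.

### 1.2 Definitions

Let $M$ be a connected smooth $n$-manifold and $g$ a time-oriented Lorentzian metric in $W^{1,p}_{\rm loc}$, where $p=7n$. Then $g$ is Hölder continuous with exponent $\alpha=6/7$. Norms and speeds refer to a complete Riemannian metric, or to the Euclidean metric in a chart.

Write $x\le y$ if $x=y$ or a future-directed Lipschitz causal curve joins $x$ to $y$. Write $x\ll y$ if a future-directed piecewise $C^1$ timelike curve does. These relations define $J^\pm$ and the open sets $I^\pm$.

**Energy conditions.** In a chart,
$$\operatorname{Ric}=\partial_c\big(A^c(g)\,\partial g\big)+Q(g)(\partial g,\partial g),\tag{1}$$
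with $A^c$ and $Q$ smooth in $g$. So $\operatorname{Ric}(X,X)$ is a distribution for every $W^{1,p}$ vector field $X$, and it depends continuously on $X$.

* The *null energy condition* (NEC) requires $\operatorname{Ric}(X,X)\ge0$ for all local null $W^{1,p}$ fields.
* The *strong energy condition* (SEC) requires it for all local smooth timelike fields. By approximation it then holds for all causal $W^{1,p}$ fields.

We only use test fields whose components are smooth functions of the components of $g$.

**Geodesics.** A *geodesic* is a curve $\gamma$ with absolutely continuous velocity such that, for almost every parameter, $\gamma$ is at a Lebesgue point of the Christoffel symbols $\Gamma$ and $\ddot\gamma+\Gamma(\dot\gamma,\dot\gamma)=0$ holds with the Lebesgue value. A *limit geodesic* is a locally uniform limit of geodesics whose speeds are locally uniformly bounded above and away from zero. Neither notion refers to a regularisation.

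Where $g$ is $C^1$, limit geodesics are classical geodesics. Where $g$ is Lipschitz, they are $C^{1,1}$ Filippov solutions of the geodesic equation, which is the notion used in [3]. Indeed, Lebesgue values lie in the Filippov set, and Filippov solutions are closed under $C^1$ limits.

**Trapped surfaces.** Let $S$ be a smooth compact spacelike submanifold of codimension two and dimension $k$, with trivial normal bundle. A *collar* is a smooth embedding $\Phi:S\times[-\delta_0,\delta_0]^2\to M$ such that $\Phi(x,0,0)=x$, the leaves $S_{s,t}=\Phi(S,s,t)$ are spacelike, and $Z=\partial_s\Phi$ is future timelike.

Let $\nu^\pm$ be the null normals of the leaves with $g(\nu^\pm,Z)=-1$. Their expansions $\theta^\pm=\operatorname{tr}_{S_{s,t}}\nabla\nu^\pm$ are defined almost everywhere on the collar. For a continuous function $\beta>0$ on $S$, we say that $S$ *has expansion at most $-\beta$* if, for some collar,
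$$\liminf_{\delta\downarrow0}\ \delta^{-2}\int_{S\times[0,\delta]^2}\ \sum_\pm(\theta^\pm+\beta)_+^k=0 .\tag{2}$$

Similarly, a smooth spacelike hypersurface $\Sigma$ *has mean curvature at most $-\beta$* if every compact domain $\Sigma'\subset\Sigma$ has a one-parameter collar, with $\partial_s\Phi$ future timelike, such that
$$\liminf_{\delta\downarrow0}\ \delta^{-1}\int_{\Sigma'\times[0,\delta]}(H+\beta)_+^{n-1}=0 .\tag{3}$$
Here $H$ is the divergence of the future unit normal of the leaves.

An almost everywhere bound in a neighbourhood, the kind of condition used in [3], implies (2) or (3). If $g$ is $C^1$ near the submanifold, these are the classical pointwise conditions.

### 1.3 Results

**Theorem A (no bubbles).** *Let $n\ge3$ and let $g\in W^{1,7n}_{\rm loc}$ satisfy the NEC. Then $w\ll x\le y$ implies $w\ll y$, and so does $w\le x\ll y$. In particular $J^\pm(x)\subset\overline{I^\pm(x)}$ for every $x$.*

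**Theorem B (Penrose).** *Let $n\ge3$ and let $g\in W^{1,7n}_{\rm loc}$ satisfy the NEC. Suppose that $M$ has a noncompact Cauchy hypersurface, and contains a compact surface $S$ as above, without boundary, with expansion at most $-\beta$ for a constant $\beta>0$. Then there is a future-inextendible null limit geodesic $\gamma:[0,b)\to\partial I^+(S)$, starting on $S$, with $b\le (n-2)/\beta$.*

**Theorem C (Hawking).** *Let $n\ge2$ and let $g\in W^{1,7n}_{\rm loc}$ satisfy the SEC. Let $\Sigma$ be a smooth spacelike Cauchy hypersurface with mean curvature at most $-\beta$ for a constant $\beta>0$. Then every future-directed causal curve starting on $\Sigma$ has Lorentzian length at most $(n-1)/\beta$.*

All three rest on Theorem 3.1, which shows that the velocities of achronal null geodesics of the regularised metrics do not blow up.

We do not claim that the exponent $7n$ is optimal. We do not treat $W^{1,2}$ metrics, or the version of Hawking's theorem without global hyperbolicity.

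### 1.4 Standard facts

We use smooth causality theory and Raychaudhuri's equation [9, 15], and two facts about continuous metrics [6, 17].

* **Limit curves.** If $g_i\to g$ locally uniformly, a uniform limit of equi-Lipschitz $g_i$-causal curves is constant or, up to parametrisation, $g$-causal.
* **Stability.** A continuous spacetime is globally hyperbolic exactly when it has a Cauchy hypersurface. In that case there is a smooth globally hyperbolic metric $\hat g$ with strictly wider cones.

In the globally hyperbolic case, $\hat g$-causal curves between two compact sets stay in a compact set and have bounded Riemannian length. Also, $J^+$ of a compact set is closed.

Throughout, $\eta_0$ is the Minkowski metric, $N=\partial_0$, and $c_0>0$ is a sufficiently small dimensional constant.

## 2. Regularisation

For a smooth metric $g$, let $e[g]\ge0$ be the smallest function such that $\operatorname{Ric}(X,X)\ge-e[g]\,|X|^2$ for all null $X$.

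Call a continuous spacetime $(M,g)$ of dimension $k+2\ge3$ *admissible* if there are smooth symmetric tensors $g_\varepsilon$ with the following properties on every relatively compact coordinate ball.

1. $g_\varepsilon\to g$ uniformly and in $W^{1,2k}$.
2. $e[g_\varepsilon]\to0$ in $L^k$.
3. There is $\Lambda$ such that, for small $\varepsilon$, all points $x,y$ and all sub-balls $B_\rho$,
$$|g_\varepsilon(x)-g_\varepsilon(y)|\le\Lambda|x-y|^{\alpha},\qquad \frac1{|B_\rho|}\int_{B_\rho}\big(|\partial g_\varepsilon|^2+e[g_\varepsilon]\big)\le\Lambda\rho^{-2/7}.\tag{4}$$

We do not require the cones of $g_\varepsilon$ to lie inside those of $g$.

**Proposition 2.1.** *Let $g\in W^{1,p}_{\rm loc}$, $p=7n$. If $n\ge3$ and the NEC holds, then $(M,g)$ is admissible. If the SEC holds, then $(M\times\mathbb R,\,g+dz^2)$ is admissible.*

*Proof.* We use a Friedrichs commutator argument, as in [3, 8]. We construct $g_\varepsilon\to g$ in $W^{1,p}_{\rm loc}$ and $e_\varepsilon\to0$ in $L^{p/2}_{\rm loc}$ such that
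$$\operatorname{Ric}[g_\varepsilon](X,X)\ge-e_\varepsilon|X|^2\tag{5}$$
for all $g_\varepsilon$-null $X$ under the NEC, and for all $g_\varepsilon$-causal $X$ under the SEC.

This suffices. The inequalities of Morrey and Hölder give (4), since $n/p=1/7$. These bounds pass to $g_\varepsilon+dz^2$, whose null vectors project to $g_\varepsilon$-causal vectors.

*One chart.* Suppose $|g-\eta_0|<c_0$. Let $g_\varepsilon=g*\varrho_\varepsilon$, with $\varrho\ge0$ an even mollifier supported in $B_1$.

For a matrix $h$ near $\eta_0$, let $X_w(h)$ be the future $h$-null vector with spatial part $w$, where $|w|=1$. In the SEC case also allow convex combinations of $X_w(h)$ and $N$. This gives a compact family of smooth maps $h\mapsto X(h)$ that covers all relevant directions. For each of them, (1) gives
$$P[g]:=\operatorname{Ric}[g](X(g),X(g))=\partial_c\big(a^c(g)\partial g\big)+b(g)(\partial g,\partial g),$$
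with uniformly smooth $a^c$ and $b$. By hypothesis, $P[g]*\varrho_\varepsilon\ge0$.

Put $G=|\partial g|$, and let $D_\varepsilon(x)$ be the $L^2$ mean of $\partial g-\partial g(x)$ over $B_\varepsilon(x)$. Then $D_\varepsilon\to0$ in $L^p_{\rm loc}$, by continuity of translations. By Poincaré's inequality, the $L^2$ mean over $B_\varepsilon(x)$ of
$$y\mapsto g(y)-g_\varepsilon(x)-\partial g(x)(y-x)$$
is at most $C\varepsilon D_\varepsilon(x)$.

The divergence terms contribute to $(P[g_\varepsilon]-P[g]*\varrho_\varepsilon)(x)$ the amount
$$\big(Da^c(g_\varepsilon)\partial_cg_\varepsilon\big)\partial g_\varepsilon-\int(\partial_c\varrho_\varepsilon)(x-y)\,\big[a^c(g(y))-a^c(g_\varepsilon(x))\big]\,\partial g(y)\,dy .$$
Replace the square bracket by $Da^c(g_\varepsilon(x))\,\partial g(x)(y-x)$, and replace $\partial g(y)$ and $\partial g_\varepsilon(x)$ by $\partial g(x)$. The two terms then cancel, because $\int(\partial_c\varrho_\varepsilon)(x-y)(y-x)^d\,dy=\delta_c^d$. By Cauchy–Schwarz, the replacements cost at most
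$$C(G+D_\varepsilon)D_\varepsilon+C\varepsilon^\alpha(G+D_\varepsilon)^2 .$$
The difference of the $b$ terms obeys the same bound. This bound is uniform over the family and tends to $0$ in $L^{p/2}_{\rm loc}$. So (5) holds in the chart.

*Gluing.* Let $g_{i,\varepsilon}$ be these local mollifications, and put $g_\varepsilon=\sum\chi_ig_{i,\varepsilon}$ for a partition of unity $(\chi_i)$. Locally, $\|g_{i,\varepsilon}-g\|_p=O(\varepsilon)$ and $\varepsilon\|\partial^2g_{i,\varepsilon}\|_p\to0$. Hence
$$|g_\varepsilon-g_{i,\varepsilon}|\,\big(|\partial^2g_{i,\varepsilon}|+|\partial g_{i,\varepsilon}|^2\big)\to0\quad\text{in }L^{p/2}_{\rm loc}.\tag{6}$$
Since $\sum\chi_i=1$, we also have $\partial^2g_\varepsilon-\sum\chi_i\partial^2g_{i,\varepsilon}\to0$ in $L^p_{\rm loc}$. Therefore
$$\operatorname{Ric}[g_\varepsilon]-\sum\chi_i\operatorname{Ric}[g_{i,\varepsilon}]\to0\quad\text{in }L^{p/2}_{\rm loc}.$$
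A $g_\varepsilon$-null (or causal) vector of norm one lies within $C|g_\varepsilon-g_{i,\varepsilon}|$ of a $g_{i,\varepsilon}$-null (or causal) vector. The resulting error is controlled by (6). This proves (5). ∎

## 3. The blueshift estimate

**Theorem 3.1.** *Let $k\ge1$. Let $g$ be a smooth metric on $B_2\subset\mathbb R^{k+2}$ that satisfies $|g-\eta_0|\le c_0$ and the bounds (4). Let $\gamma$ be an affinely parametrised null geodesic segment in $B_1$ that is achronal in $B_2$. Then*
$$\sup|\dot\gamma|\le C(k,\Lambda)\inf|\dot\gamma| .$$

The idea is as follows. Let $L$ be the tangent of the ray, and consider $g(L,L)$ at nearby points. The blueshift is the integral of the derivative of this function across the null plane $L^\perp$. After integration along the ray, the energy condition makes the function almost superharmonic in a strongly boosted frame, and achronality makes it almost nonnegative on $L^\perp$. A mean value formula on each of the two half-spaces then bounds the derivative.

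### 3.1 Approximate superharmonicity

In the next lemma, vectors are constant and act as directional derivatives.

**Lemma 3.2.** *Let $\eta$ be a constant metric with $|\eta-\eta_0|\le c_0$. Let $L$ be future $\eta$-null, let $E_1,\dots,E_k$ be $\eta$-orthonormal and orthogonal to $L$, and let $\eta(L,N')=-1$. Let $\psi\ge0$ be Lipschitz with compact support in $B_2$, and suppose $|g-\eta|\le m$ on that support. Then, for $0<s\le1$,*
$$\int\psi\Big(\sum_AE_A^2+s^2N'^2\Big)g(L,L)\le C\int\Big(|L\psi|+s^2\sum_A|E_A\psi|+(s^4+m)|\partial\psi|\Big)|\partial g|+C\int\psi\big(|\partial g|^2+e[g]\big).$$
*The constant depends only on $k$ and a bound for the norms of the vectors.*

*Proof.* Let $R=\partial_c(A^c(\eta)\partial g)$ be the linearised Ricci tensor:
$$2R_{ab}=\eta^{cd}\big(\partial_a\partial_cg_{bd}+\partial_b\partial_cg_{ad}-\partial_c\partial_dg_{ab}-\partial_a\partial_bg_{cd}\big).$$
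For a future $\eta$-null vector $X$, let $\tilde X$ be the future $g$-null field with the same spatial components. Then $|\tilde X-X|\le Cm$ and $|\partial\tilde X|\le C|\partial g|$ on the support of $\psi$. Integrate $\psi\operatorname{Ric}(\tilde X,\tilde X)\ge-C\psi\,e[g]$ by parts using (1), and freeze the coefficients. This gives
$$-\int\psi R(X,X)\le C\int\Big(m|\partial\psi||\partial g|+\psi\big(|\partial g|^2+e[g]\big)\Big).\tag{7}$$

Let $\underline L$ be the null vector orthogonal to the $E_A$ with $\eta(L,\underline L)=-1$. The $2k$ vectors $X=L\pm sE_A+\tfrac12s^2\underline L$ are future null. The average of $R(X,X)$ over them is
$$R(L,L)+s^2R(L,\underline L)+\frac{s^2}k\sum_AR(E_A,E_A)+\frac{s^4}4R(\underline L,\underline L).$$
Insert $\eta^{-1}=-L\otimes\underline L-\underline L\otimes L+\sum E_A\otimes E_A$ into the formula for $R$. We find:

* $2R(L,L)=-\sum E_A^2\,g(L,L)$, up to terms containing a derivative along $L$.
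* $2R(L,\underline L)=-\underline L^2g(L,L)$, up to terms containing a derivative along $L$ or some $E_A$.
* Every term of $R(E_A,E_A)$ contains a derivative along $L$ or some $E_B$.

Every term of $\underline L^2-N'^2$ also contains such a derivative, since $\underline L-N'$ lies in the span of $L$ and the $E_A$.

Now average (7). In each remainder term, move the indicated derivative onto $\psi$. In the $s^4$ term, move either derivative. This gives the lemma. ∎

### 3.2 Proof of Theorem 3.1

Constants depend only on $k$ and $\Lambda$. Take $\gamma$ future-directed. Reparametrise it by $v\in I$ so that $L=d\gamma/dv$ satisfies $1\le|L|\le2$; initially $v=x^0$. Put
$$a(v)=-g(L,N),\qquad \xi(v)=\frac{g_{\gamma(v)}(L,\cdot)}{a(v)},\qquad F(v,w)=\frac{g_{\gamma(v)+w}(L(v),L(v))}{a(v)} .$$
Then $a$ is bounded above and below, $\xi(N)=-1$, $F(v,0)=0$, and $F$ is uniformly $\alpha$-Hölder in $w$. For a curve $c(v)=\gamma(v)+w(v)$,
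$$a^{-1}g(c',c')=F(v,w)+2\xi(w')+O\big(|w|^\alpha|w'|+|w'|^2\big).\tag{8}$$

**Step 1: comparison curves and regularity of the direction.** Let $\rho$ be small and put $h=\rho^{4/7}$. Then
$$\rho/h=h^{3/4},\qquad (\rho/h)^2=\rho^\alpha,\qquad h\rho^\alpha=\rho^{10/7}.$$
Suppose $[v-h,v+h]\subset I$, and let $\xi^-$ and $\xi^+$ be the means of $\xi$ over the left and right halves. We claim that, for $|Y|\le2\rho$,
$$\begin{aligned}\gamma(v-h)&\ll\gamma(v)+Y+\big(\xi^-(Y)+C_0\rho^{10/7}\big)N,\\ \gamma(v+h)&\gg\gamma(v)+Y+\big(\xi^+(Y)-C_0\rho^{10/7}\big)N .\end{aligned}\tag{9}$$

For the first relation, take $w(v-h)=0$ and $w'=(Y+\xi(Y)N)/h+C_0\rho^\alpha N$. For the second, take $w(v+h)=0$ and $w'=-(Y+\xi(Y)N)/h+C_0\rho^\alpha N$. In both cases $\xi(w')=-C_0\rho^\alpha$. Once $\rho$ is small in terms of $C_0$, we have $|w|\le C\rho$ and $|w'|\le C\rho/h$, with $C$ independent of $C_0$. So (8) is negative for large $C_0$, which proves (9).

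Achronality and (9) force $(\xi^+-\xi^-)(Y)\le2C_0\rho^{10/7}$ for all $|Y|\le2\rho$. Thus $|\xi^+-\xi^-|\le Ch^{3/4}$. For $h$ bounded below, this inequality is trivial. Summing over successive halvings shows that the mean of $\xi$ over any interval of length $h$ is within $Ch^{3/4}$ of its value at either endpoint.

Hence $\xi$ is bounded in $C^{3/4}$, and so is the direction of $\gamma$. The Riemannian analogue of this regularity is due to Lytchak and Yaman [13].

**Step 2: reduction.** By Step 1, we can cut $\gamma$ into boundedly many pieces and rotate the spatial coordinates on each, so that its direction is within $Cc_0$ of $\partial_0+\partial_1$. On such a piece use the parameter $v=x^1$. Relations (8) and (9) hold for this parameter too.

Apply Gram–Schmidt for $g_{\gamma(v)}$ to the vectors $\partial_i+\xi(\partial_i)N$, $2\le i\le k+1$. This gives an orthonormal basis $E_A(v)$ of $\ker\xi\cap\ker dx^1$, within $Cc_0$ of the coordinate vectors. The quantities $L$, $a$ and $E_A$ are bounded in $C^{3/4}$.

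Write the affine velocity as $\dot\gamma=\mu L$. The geodesic equation gives $\frac d{d\lambda}g(\dot\gamma,N)=\frac12(Ng)(\dot\gamma,\dot\gamma)$, that is,
$$\frac d{dv}\log(\mu a)=-\tfrac12\,\partial_NF(v,0).$$
The piece may be replaced by any subsegment. So it suffices to prove, for both signs $\sigma=\pm1$, that
$$\sigma\int_I\partial_NF(v,0)\,dv\ge-C.\tag{10}$$

**Step 3: a mean value formula.** Let $q=17/20$. For $0<r\le r_0$, with $r_0$ small, put
$$\ell=r^{q},\qquad T=r^{11/20},\qquad\vartheta=T^{3/4},\qquad\delta=\ell^{10/7}=r^{17/14}.$$
Then $r\le\ell\le T$, $\ \ell\vartheta=r^{101/80}\le\delta$, and $\delta^\alpha=r^{51/49}$.

For $z=(z_0,z')\in\mathbb R^{1+k}$ define
$$W_vz=\sigma rz_0N+\ell\sum_Az_AE_A(v),\qquad f_v(z)=F(v,W_vz),$$
$$\zeta(z)=(1-|z|^2)_+^4,\qquad\varphi(z)=(z_0)_+\,\zeta(z),$$
$$\mathcal M(r)=-\frac1r\int_I\int_{z_0>0}f_v\,\partial_{z_0}\zeta\;dz\,dv .$$
Clearly $|\mathcal M(r_0)|\le C$.

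As $r\to0$, $\mathcal M(r)$ tends to a fixed positive multiple of the left side of (10). To see this, Taylor expand the smooth function $F$ in $w$. The terms linear in $z'$ integrate to zero, and $\ell^2/r\to0$.

We have $r\partial_rf_v=z_0\partial_{z_0}f_v+q\,z'\cdot\nabla_{z'}f_v$. On $\{z_0>0\}$,
$$z'\partial_{z_0}\zeta=\nabla_{z'}\varphi,\qquad z_0\partial_{z_0}\zeta=\partial_{z_0}\varphi-\zeta .$$
Differentiating $\mathcal M$ and integrating by parts therefore gives
$$r^2\mathcal M'(r)=\int_I\big(\mathcal A[f_v]-\mathcal B[f_v]\big)\,dv,$$
where
$$\mathcal A[f]=\int\varphi\,(\partial_{z_0}^2+q\Delta_{z'})f\,dz,\qquad\mathcal B[f]=\int f(0,z')\,\zeta(0,z')\,dz' .$$
The second derivatives of $\varphi$ are finite measures. So both functionals are bounded by $C\sup_{|z|\le1}|f|$, and in particular by $C\ell^\alpha$ when $f=f_v$. Also, $\mathcal A$ vanishes on constants.

We shall prove
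$$\int_I\mathcal A[f_v]\,dv\le Cr^{141/140},\qquad\int_I\mathcal B[f_v]\,dv\ge-Cr^{141/140}.\tag{11}$$
These give $\mathcal M'(r)\le Cr^{-1+1/140}$, which is integrable at $0$. Hence $\mathcal M(0+)\ge\mathcal M(r_0)-C$, and (10) follows.

**Step 4: the term $\mathcal A$, by the energy condition.** Choose at most $C/T$ hat functions $\chi$, each supported in a subinterval of $I$ of length $2T$ and with $|\chi'|\le1/T$. Choose them so that their sum is at most $1$, and equals $1$ outside a set of measure $3T$. That set contributes at most $CT\ell^\alpha\le Cr^{5/4}$.

Fix one $\chi$, with centre $v_0$. Denote values at $v_0$ by a subscript $0$, and let $\eta=g_{\gamma(v_0)}$. Put
$$\tilde f_v(z)=a_0^{-1}g_{\gamma(v)+W_0z}(L_0,L_0).$$
On the support of $\chi$, the quantities $L,a,E_A$ vary by $O(\vartheta)$. So for $|z|\le1$,
$$\big|f_v(z)-\tilde f_v(z)+\tilde f_v(0)\big|\le C(\ell\vartheta)^\alpha+C\vartheta\ell^\alpha\le C\delta^\alpha .$$
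Thus $\mathcal A[f_v]=\mathcal A[\tilde f_v]+O(\delta^\alpha)$.

The map $(v,z)\mapsto x=\gamma(v)+W_0z$ is injective, since $x^1=v$. It has constant Jacobian $D\approx r\ell^k$. Set
$$\psi(x)=\chi(v)\varphi(z),\qquad N'=N/a_0,\qquad s=\frac{a_0r}{\sqrt q\,\ell}\le1 .$$
Then
$$\int\chi\,\mathcal A[\tilde f_v]\,dv=\frac{q\ell^2}{a_0D}\int\psi\Big(\sum_AE_{A,0}^2+s^2N'^2\Big)g(L_0,L_0)\,dx .$$

We estimate the quantities in Lemma 3.2. On the support of $\psi$ we have $|g-\eta|\le CT^\alpha$. At points with $x^1=v$,
$$|L(v)\psi|\le C/T,\qquad|E_{A,0}\psi|\le C/\ell,\qquad|\partial\psi|\le C/r .$$
The vector $L_0-L(v)$ lies in the span of $N$ and the $E_{A,0}$, and has size $O(\vartheta)$. Its $N$ coefficient is $\eta(L_0,L)/a_0$. This is $O(T^\alpha)$, because
$$2\eta(L_0,L)=\eta(L,L)-\eta(L-L_0,L-L_0).$$
Therefore
$$|L_0\psi|\le C\big(1/T+\vartheta/\ell+T^\alpha/r\big).$$

The support of $\psi$ is covered by $C(T/r)(\ell/r)^k$ balls of radius $r$, of total volume at most $CTD$. By (4), the integrals of $|\partial g|$ and of $|\partial g|^2+e[g]$ over it are at most $CTDr^{-1/7}$ and $CTDr^{-2/7}$. Lemma 3.2 now gives
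$$\int\chi\,\mathcal A[\tilde f_v]\,dv\le CT\Big[\Big(\frac{\ell^2}T+\ell\vartheta+\frac{\ell^2T^\alpha}r+\frac{r^2}\ell\Big)r^{-1/7}+\ell^2r^{-2/7}\Big].$$
The $s^4$ term has been absorbed using $r^3/\ell^2\le r^2/\ell$.

The four terms in parentheses are powers of $r$ with exponents $\frac{23}{20},\frac{101}{80},\frac{41}{35},\frac{23}{20}$. The last term is $r^{99/70}$. Since $\frac{23}{20}-\frac17=\frac{141}{140}$, summing over $\chi$ proves the first half of (11).

**Step 5: the term $\mathcal B$, by achronality.** Extend $E_A$ by constants outside $I$, and mollify it at scale $T$ to obtain $\tilde E_A$. Then $|\tilde E_A-E_A|\le C\vartheta$ and $|\tilde E_A'|\le C\vartheta/T$.

Fix $|z'|\le1$ and put $Y(v)=\ell\sum z_A\tilde E_A(v)$. Then
$$|Y|\le2\ell,\qquad|\xi(Y)|\le C\delta,\qquad|Y'|\le Cr^{7/10},\qquad f_v(0,z')=F(v,Y(v))+O(\delta^\alpha).$$
Let $h=\ell^{4/7}$, and let $I'$ be $I$ with an interval of length $h$ removed at each end. For $v\in I'$, Step 1 gives $|\xi^\pm(Y(v))|\le C\delta+C\ell h^{3/4}\le C\delta$. So (9), with $\rho=\ell$, yields a constant $C_1$ such that
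$$\gamma(v-h)\ll\gamma(v)+Y(v)+C_1\delta N,\qquad\gamma(v)+Y(v)-C_1\delta N\ll\gamma(v+h).\tag{12}$$

For a large constant $C_2$ define
$$b(v)=\tfrac12F(v,Y(v))+\xi(Y'(v))+C_2\delta^\alpha .$$
We claim that $\int_{I'}b\ge-2C_1\delta$.

Suppose not. Then there is $[v_1,v_2]\subset I'$ on which $t(v)=C_1\delta+\int_{v_1}^vb$ stays in $[-C_1\delta,C_1\delta]$ and ends at $-C_1\delta$. Consider $c=\gamma+Y+tN$ on this interval. Since $|Y'|+|b|\le Cr^{7/10}$, formula (8) gives
$$a^{-1}g(c',c')=F(v,Y+tN)-F(v,Y)-2C_2\delta^\alpha+O(r^{7/5}).$$
This is negative if $C_2$ is large and then $r_0$ is small. So $c$ is future timelike. Together with (12), this gives $\gamma(v_1-h)\ll\gamma(v_2+h)$, contradicting achronality.

Multiply the claimed inequality by $\zeta(0,z')$ and integrate in $z'$. The term $\xi(Y')$ is odd in $z'$ and drops out. The set $I\setminus I'$ contributes $O(h\ell^\alpha)=O(\delta)$. Hence $\int_I\mathcal B[f_v]\,dv\ge-C\delta^\alpha$. This proves (11), and the theorem. ∎

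Covering a compact set by finitely many charts gives the form we shall use.

**Corollary 3.3.** *Let $(M,g)$ be admissible, $K\subset M$ compact and $l>0$. There is $C$ such that, for small $\varepsilon$, every achronal null $g_\varepsilon$-geodesic in $K$ of Riemannian length at most $l$ satisfies $\sup|\dot\gamma|\le C\inf|\dot\gamma|$.*

## 4. Absence of bubbles

We need the standard first variation argument.

**Lemma 4.1.** *Let $\gamma:[0,\lambda]\to M$ be a future null geodesic of a smooth metric. Let $\kappa_0,\kappa_1$ be smooth curves with $\kappa_0(0)=\gamma(0)$ and $\kappa_1(0)=\gamma(\lambda)$. If*
$$g(\kappa_1'(0),\dot\gamma(\lambda))<g(\kappa_0'(0),\dot\gamma(0)),$$
*then $\kappa_0(h)\ll\kappa_1(h)$ for all small $h>0$.*

*Proof.* In a parallel frame, let $V$ interpolate linearly between $\kappa_0'(0)$ and $\kappa_1'(0)$. Take a variation with field $V$ and end curves $\kappa_0,\kappa_1$. The derivative of $g(\dot\gamma,\dot\gamma)$ under this variation is $2g(\nabla_{\dot\gamma}V,\dot\gamma)$, a negative constant. ∎

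By Proposition 2.1, the next statement contains Theorem A.

**Theorem 4.2.** *The conclusions of Theorem A hold in every admissible spacetime.*

*Proof.* Take a chart with $|g-\eta_0|<c_0$ on $\overline{B_3}$. Cut off $g$ and $g_\varepsilon$ to $\eta_0$, leaving them unchanged on $B_2$. This gives globally hyperbolic metrics on $\mathbb R^{k+2}$, for which causal curves with endpoints in $B_{1/10}$ stay in $B_1$. We first prove, for $x,y$ near the origin, that
$$x\le y\quad\Longrightarrow\quad x-sN\ll y\ \text{ for all small }s>0.\tag{13}$$

*A Lipschitz retarded time.* On $U=B_{1/100}$ define the continuous function
$$u_\varepsilon(w)=\max\{s:\ x+sN\le_{g_\varepsilon}w\}.$$
A point $w$ off the line $x+\mathbb RN$ is reached from $x+u_\varepsilon(w)N$ by an achronal null geodesic. Normalise it by $g_\varepsilon(\dot\gamma(0),N)=-1$. Theorem 3.1 bounds its speed. By Lemma 4.1, for every unit vector $V$ and small $h>0$,
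$$u_\varepsilon(w+hV)\ge u_\varepsilon(w)-Ch .$$
Hence $u_\varepsilon$ is $C$-Lipschitz on segments avoiding the line, and by continuity on all of $U$.

A subsequence converges uniformly to a $C$-Lipschitz function $u$. It satisfies $u(x+sN)=s$. By limit curves, $x+u(w)N\le w$.

The function $u$ is nondecreasing on $g$-timelike segments, because these are $g_\varepsilon$-timelike for small $\varepsilon$. It is then nondecreasing on every causal curve $c$ in $U$. Indeed, at almost every $t$ and for every $\iota>0$,
$$u(c(t+h))\ge u\big(c(t)+h(c'(t)+\iota N)\big)-C\iota h-o(h)\ge u(c(t))-C\iota h-o(h).$$
In particular, $x\le y$ implies $u(y)\ge0$.

*Constructing a timelike curve.* Fix a small $\iota>0$. By uniform continuity of $g$ and convexity of the cones, there is $h\in(0,1)$ with the following property: if $w'\le w$ and their $x^0$ coordinates differ by at most $h$, then the segment from $w'-\iota hN$ to $w$ is timelike.

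Put $w_0=y$. Given $w_i$, take a causal curve from $x+u(w_i)N$ to $w_i$. Follow it backwards from $w_i$ for coordinate time $h$, or to its initial point if that comes first. Call the point reached $w'$, and put $w_{i+1}=w'-\iota hN$. Stop if $w'$ was the initial point.

By monotonicity, $u(w')\ge u(w_i)$. Hence
$$w_{i+1}\ll w_i,\qquad u(w_{i+1})\ge u(w_i)-C\iota h .$$
Each step except the last lowers the nonnegative quantity $w_i^0-x^0-u(w_i)$ by at least $h/2$. So there are $O(1/h)$ steps, and $u(w_i)\ge-C\iota$ throughout. All the curves lie in $J^+(x-C\iota N)\cap J^-(y)$, so the construction stays in $U$.

The final point is $x+sN$ with $s\ge-C\iota$. Thus $x-C\iota N\ll y$, which proves (13).

Now suppose $w\ll x\le y$ in $M$. Cut the causal curve into finitely many pieces to which (13) applies. Since $I^+(w)$ is open, (13) carries membership of $I^+(w)$ from the start of each piece to its end. So $w\ll y$. The other assertion follows by reversing time. ∎

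## 5. Focusing

We now replace the pointwise focusing argument by a volume estimate. This strategy was used in the timelike case in [3]. The treatment of the curvature error is modelled on comparison under integral Ricci bounds [16]; see also [1].

**Theorem 5.1.** *Let $(M,g)$ be admissible and globally hyperbolic, of dimension $k+2$. Let $S$ be compact, possibly with boundary, and satisfy (2). Let $y\in\partial I^+(S)$ lie outside $S\cup J^+(\partial S)$.*

*For every neighbourhood of $y$ and every $\delta_1>0$ there is a null geodesic $\gamma:[0,\lambda]\to M$, ending in that neighbourhood, such that:*

1. *$\gamma(0)=\Phi(x,s,t)$ with $x\in S$ and $s,t\in[0,\delta_1]$, and $\dot\gamma(0)$ is $\nu^+$ or $\nu^-$;*
2. *$\gamma$ avoids $I^+(S_{s,t})$;*
3. *$\lambda\le k/\beta(x)$;*
4. *on any initial segment contained in a compact set $K'$, its speed lies in $[1/C_{K'},C_{K'}]$, where $C_{K'}$ does not depend on $y$, the neighbourhood or $\delta_1$.*

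*Proof.* Let $\hat g$ be as in §1.4. Outside compact sets that exhaust $M$ slowly as $\varepsilon\to0$, glue $g_\varepsilon$ to a fixed smooth metric that is close to $g$ in the fine $C^0$ topology. We may thus assume that each $g_\varepsilon$ is Lorentzian on all of $M$, with cones inside those of $\hat g$. Then $g_\varepsilon$ is globally hyperbolic, and the properties defining admissibility still hold. A subscript $\varepsilon$ refers to $g_\varepsilon$.

**Step 1: the light fronts sweep out a definite volume.** Choose a small coordinate ball $B$ about $y$. Take it so that $\bar B$ lies in the given neighbourhood and misses the closed set $S\cup J^+(\partial S)$.

Choose $y^\pm\in B$ with $y^-\ll y\ll y^+$. Then $y^+\in I^+(S)$. By Theorem 4.2, $y^-\notin J^+(S)$.

Decrease $\delta_1$ and choose small balls $B^\pm\subset B$ about $y^\pm$. By openness of $\ll$ and by limit curves, the following hold for all small $\varepsilon$ and all $s,t\in[0,\delta_1]$:

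* $B^+\subset I^+_\varepsilon(S_{s,t})$;
* $B^-$ misses $J^+_\varepsilon(S_{s,t})$;
* $\bar B$ misses $S_{s,t}\cup J^+_\varepsilon(\partial S_{s,t})$.

Let $K$ be a compact set containing all $\hat g$-causal curves from the collar to $\bar B$. In Steps 1 and 2, constants are independent of $\varepsilon$ and of the parameters $\delta,t$ introduced next.

For $0<\delta\le\delta_1$ and $t\in[0,\delta]$ put
$$u(w)=\sup\big(\{0\}\cup\{s\in[0,\delta]:w\in J^+_\varepsilon(S_{s,t})\}\big),\qquad\Omega=B\cap\{0<u<\delta\}.$$
For $0<s<\delta$ we have $\{u\ge s\}=J^+_\varepsilon(S_{s,t})$ and $\{u>s\}=I^+_\varepsilon(S_{s,t})$. So $u$ is continuous.

Each $w\in\Omega$ is reached by an achronal null geodesic leaving the interior of $S_{u(w),t}$ normally. Normalise it by $g_\varepsilon(\dot\gamma(0),Z)=-1$. By Corollary 3.3 and Lemma 4.1, exactly as in §4, $u$ is $C$-Lipschitz on segments in $\Omega$.

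Since $u=\delta$ on $B^+$ and $u=0$ on $B^-$, every segment from $B^+$ to $B^-$ has length at least $\delta/C$ inside $\Omega$. By Fubini's theorem, there is $c_1>0$ with
$$\operatorname{vol}_\varepsilon(\Omega)\ge c_1\delta.\tag{14}$$

**Step 2: Jacobians.** Let $P=\operatorname{int}S\times(0,\delta)\times\{\pm\}$. Give it the measure $d\omega=dA\,ds$, where $dA$ is the $g_\varepsilon$-area of $S_{s,t}$. Its total mass is at most $C\delta$.

For $\omega=(x,s,\pm)$, let $\gamma_\omega$ be the $g_\varepsilon$-geodesic with initial velocity $\nu^\pm_\varepsilon$ at $\Phi(x,s,t)$. Let $b(\omega)$ be the supremum of those $\lambda\ge0$ for which
$$\gamma_\omega((0,\lambda])\subset\big(K\cap\partial I_\varepsilon^+(S_{s,t})\big)\setminus S_{s,t}.$$
By Corollary 3.3, the speeds on these segments are bounded above and below. Hence $b\le C$.

Let $\mathcal D=\{(\omega,\lambda):0<\lambda<b(\omega)\}$. There are no focal points on $\mathcal D$.

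The map $(\omega,\lambda)\mapsto\gamma_\omega(\lambda)$ is injective on $\mathcal D$. Two segments that meet have the same $s$, since $u=s$ on them. They are tangent, since otherwise a corner would lead into $I_\varepsilon^+(S_{s,t})$. They then coincide, since neither returns to the leaf.

The image of $\mathcal D$ contains almost all of $\Omega$. To see this, start each geodesic at its last point on the leaf, and note that the graph of $b$ is a null set.

The variation field in $s$ has constant product $-1$ with $\dot\gamma_\omega$, and the variation fields in $x$ are orthogonal to $\dot\gamma_\omega$. So the volume Jacobian equals the area Jacobian of the cross-sections. Write it as $j_\omega(\lambda)^k$. For Borel functions $f\ge0$, injectivity gives
$$\int_{\mathcal D}f(\gamma_\omega(\lambda))\,j_\omega(\lambda)^k\,d\lambda\,d\omega\le\int_Kf\,d{\operatorname{vol}}_\varepsilon.\tag{15}$$

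Write $e=e[g_\varepsilon]$. Raychaudhuri's equation and the speed bound give
$$j(0)=1,\qquad j'(0)=\theta_\varepsilon(\omega)/k,\qquad j''\le C\,e(\gamma_\omega)\,j .$$
Define the error of a ray by
$$\mathcal E(\omega)=(\theta_\varepsilon(\omega)+\beta(x))_++\int_0^{b(\omega)}e(\gamma_\omega)\,j_\omega\,d\lambda .$$
For $0\le\lambda'\le\lambda<b(\omega)$ we obtain
$$j(\lambda)\le1-\frac{\beta(x)\lambda}k+C_3\mathcal E,\qquad j(\lambda')\ge\min\{1,j(\lambda)\}-C_3\mathcal E .\tag{16}$$
The second inequality holds because $j$ differs from a concave function by $O(\mathcal E)$.

By Hölder's inequality and (15),
$$\int_P\mathcal E^k\,d\omega\le C\int_P(\theta_\varepsilon+\beta)_+^k\,d\omega+C\int_Ke^k .$$
Now $\theta_\varepsilon\to\theta$ in $L^k$ on the collar, and $e\to0$ in $L^k(K)$. So, by (2), for any $\iota>0$ we can fix $\delta$ such that, for every small $\varepsilon$, some $t=t(\varepsilon)\in[0,\delta]$ satisfies
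$$\int_P\mathcal E^k\,d\omega\le\iota\delta.\tag{17}$$

**Step 3: many rays are short and uncompressed.** The part of $\mathcal D$ where $j<\mu$ has an image of volume at most $C\mu^k\delta$. Fix $\mu\in(0,1)$ so that this is at most $c_1\delta/4$.

On rays with $C_3\mathcal E>\mu/2$, (16) gives $j\le C\mathcal E/\mu$. By (17), their image has volume at most $C\mu^{-k}\iota\delta$. Fix $\iota$ so that this is at most $c_1\delta/4$. Then fix $\delta$ as in (17).

By (14), the remaining set
$$\mathcal G=\{(\omega,\lambda)\in\mathcal D:\ \gamma_\omega(\lambda)\in B,\ \ j_\omega(\lambda)\ge\mu,\ \ C_3\mathcal E(\omega)\le\mu/2\}$$
has an image of volume at least $c_1\delta/2$. For $(\omega,\lambda)\in\mathcal G$, (16) gives
$$\lambda\le k/\beta(x),\qquad\mu/2\le j_\omega\le2\ \text{ on }[0,\lambda].$$
In particular, $\mathcal G$ has measure at least $2^{-k-1}c_1\delta$.

Average over $\mathcal G$ and use (15). For every integrable Borel function $f\ge0$, there is then $(\omega,\lambda)\in\mathcal G$ with
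$$\int_0^\lambda f(\gamma_\omega(\lambda'))\,d\lambda'\le C\int_Kf,\tag{18}$$
where $C$ does not depend on $\varepsilon$.

**Step 4: passage to the limit.** We use Fuglede's method [7]. Regard the Christoffel symbols as tensors by subtracting a smooth connection. Choose $\varepsilon_i\to0$ such that the symbols $\Gamma_i$ of $g_{\varepsilon_i}$ satisfy $\|\Gamma_i-\Gamma\|_{L^2(K)}\le4^{-i}$.

By the Vitali–Carathéodory theorem, there is a lower semicontinuous $\Theta\in L^2(K)$ that is infinite at the non-Lebesgue points of $\Gamma$ and elsewhere satisfies
$$\Theta\ge|\Gamma|+\sum_i2^i|\Gamma_i-\Gamma| .$$

For each $\varepsilon_i$, use (18) to choose a segment $\gamma_i$ from $\mathcal G$ with $\int\Theta(\gamma_i)^2\le C$. By the geodesic equation, these curves are bounded in $W^{2,2}$. Their parameter lengths are bounded above and below. After linear rescaling to a common interval, a subsequence converges in $C^1$, and weakly in $W^{2,2}$, to a curve $\gamma$.

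Fatou's lemma gives $\int\Theta(\gamma)^2\le C$. So $\gamma$ is at a Lebesgue point of $\Gamma$ for almost every parameter. For $i\ge l$,
$$|\Gamma_i(\gamma_i)-\Gamma(\gamma)|\le2^{1-l}\Theta(\gamma_i)+|\Gamma_l(\gamma_i)-\Gamma_l(\gamma)|+2^{-l}\Theta(\gamma).$$
Letting $i\to\infty$ and then $l\to\infty$ shows that $\Gamma_i(\gamma_i)\to\Gamma(\gamma)$ in $L^2$. Thus $\gamma$ is a null geodesic of $g$ ending in $\bar B$.

Properties 1 and 3 pass to the limit. Property 2 follows because $\ll$ is open and stable under small uniform changes of the metric. Property 4 follows from Corollary 3.3, applied to a compact neighbourhood of $K'$. ∎

## 6. The singularity theorems

**Proof of Theorem B.** By Proposition 2.1, $(M,g)$ is admissible, with $k=n-2$.

The set $I^+(S)$ is a nonempty proper open subset of $M$. It is also a future set for any smooth metric with narrower cones, and the given Cauchy hypersurface is Cauchy for that metric. So Penrose's topological argument applies [15, proof of Theorem 14.61]. If $\partial I^+(S)$ were compact, projection along a timelike flow would map it onto a nonempty compact open subset of the connected noncompact Cauchy hypersurface. Hence $\partial I^+(S)$ is noncompact.

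Choose points $y_i\in\partial I^+(S)\setminus S$ leaving every compact set. Apply Theorem 5.1 to them with $\delta_1\to0$. We obtain null geodesics $\gamma_i:[0,\lambda_i]\to M$ with $\lambda_i\le k/\beta$. Their initial points approach $S$, and their endpoints leave every compact set.

Parametrise them by Riemannian arclength $\varsigma$. Their lengths tend to infinity. By property 4, the affine parameters $\lambda_i(\varsigma)$ are uniformly bi-Lipschitz on each bounded interval. By Arzelà–Ascoli, a subsequence of the curves and of these functions converges locally uniformly on $[0,\infty)$.

The limiting parameter $\lambda(\varsigma)$ is locally bi-Lipschitz and increases to some $b\le k/\beta$. In this parameter the limit curve is a limit geodesic $\gamma:[0,b)\to M$. It eventually leaves every compact set, because causal curves from the collar to a compact set have bounded length. So it is future-inextendible.

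The curve $\gamma$ is causal and starts on $S$. By property 2 it avoids $I^+(S)$. By Theorem A it therefore lies in $\partial I^+(S)$. It is thus achronal, and hence null. ∎

**Proof of Theorem C.** We use the familiar lift of causal curves to null curves in a product; see, for example, [14].

By Proposition 2.1, $(M\times\mathbb R,\,g+dz^2)$ is admissible, with $k=n-1$. Inextendible causal curves in the product project to inextendible causal curves in $M$. So $\Sigma\times\mathbb R$ is a Cauchy hypersurface.

Fix $w\in J^+(\Sigma)$. The causal curves from $\Sigma$ to $w$ have bounded Riemannian length. Otherwise a limit curve would be past-inextendible and contained in the closed set $J^+(\Sigma)$, which is impossible. Hence $J^-(w)\cap\Sigma$ is compact, and the supremum $\tau$ of the Lorentzian lengths of these curves is finite. We may assume $\tau>0$.

Choose a compact smooth domain $\Sigma'\subset\Sigma$ containing $J^-(w)\cap\Sigma$ in its interior. Put $S=\Sigma'\times\{0\}$ and $y=(w,\tau)$.

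The point $(w,z)$ belongs to $J^+(S)$ for $0\le z<\tau$, and does not for $z>\tau$. By Theorem 4.2, $y\in\partial I^+(S)$. Also $y\notin S\cup J^+(\partial S)$.

Let $\Phi$ be the collar of $\Sigma'$ from (3). Let $\mathbf n$ be the future unit normal of its leaves, and put $a(x,s)=-g(\mathbf n,\partial_s\Phi)$. This function is positive and continuous. For the collar $(\Phi(x,s),t)$ of $S$,
$$\nu^\pm=\frac{\mathbf n\pm\partial_z}a,\qquad\theta^\pm=\frac Ha .$$
So (3) implies (2), with the function $\beta/a(x,0)$ in place of $\beta$.

Theorem 5.1 gives geodesics ending arbitrarily near $y$, with $\lambda\le k\,a(x,0)/\beta$. Along them $\ddot z=0$ and $|\dot z|=1/a(x,s)$. At the endpoint, therefore,
$$z\le\delta_1+\frac k\beta\cdot\frac{a(x,0)}{a(x,s)} .$$
Let $\delta_1\to0$ and let the endpoints tend to $y$. This gives $\tau\le k/\beta=(n-1)/\beta$. ∎

**Example.** Let $n\ge3$ and $1-\frac2{7n}<d<1$. On $(-\infty,1)\times\mathbb R^2_y\times\mathbb R^{n-3}_z$ consider
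$$g=-dt^2+(1-t)^2h,\qquad h=\frac{|dy|^2}{1+|y|^d}+|dz|^2 .$$
This metric lies in $W^{1,7n}_{\rm loc}$. It is globally hyperbolic, because $h$ is complete.

Since $\log(1+|y|^d)$ is subharmonic, $\operatorname{Ric}[g]=\operatorname{Ric}[h]+(n-2)h\ge0$. The slices have mean curvature $-(n-1)/(1-t)$. So Theorem C applies to $\{t=0\}$ with $\beta=n-1$, and its bound is sharp.

The curvature behaves like $|y|^{d-2}$ and is not in $L^2_{\rm loc}$. Its mass in an $r$-ball centred on $\{y=0\}$ is of order $r^{n-2+d}$, whereas (1) gives $O(r^{n-1})$ for a Lipschitz metric with $\operatorname{Ric}\ge0$. The example therefore lies outside the classes treated in [3] and [10].
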